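\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FP}{\mathcal{F}}
\newcommand{\FV}{FV}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Real and integral filling volumes]{Real and integral filling volumes in groups of finite Nagata dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We show that in a group of finite Nagata dimension which satisfies Euclidean isoperimetric inequalities, the integral filling volume of every cycle is at most a constant times its real filling volume. This applies in all dimensions to mapping class groups, right-angled Artin groups, Coxeter groups, and uniform lattices, and below the rank to nonuniform lattices such as $SL_n(\Z)$.
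\end{abstract}
\maketitle

A cycle in a group can be filled by an integral chain or by a real one. Integral fillings are the ones that arise from van Kampen diagrams and their higher-dimensional analogues. Real fillings are the ones that can be computed, since finding the smallest is a linear problem, dual to a problem about bounded cocycles. Young \cite{Y11} showed that each gives a filling function which depends only on the group, and one would like to know how much is lost in passing from one to the other. In general a great deal is lost: Li and Manin \cite{LM}, answering a question of Gersten, found groups whose real filling function is polynomial and whose integral filling function is exponential. The two volumes can differ even for a curve in $\R^4$ \cite{LCY,Morgan,White84}. The strongest published bound that we know is the theorem of Young \cite{Y18} that the integral filling volume of a cycle $\alpha$ in $\R^n$ is at most $c(n,\nu)$ times that of $\nu\alpha$. Its proof rests on uniformly rectifiable subsets of $\R^n$, and it does not bound the ratio of integral to real filling volume. In this note, we will show that this ratio is bounded, cycle by cycle, in every group of finite Nagata dimension which satisfies Euclidean isoperimetric inequalities. The argument needs neither a linear structure nor a doubling condition, so it applies to groups of exponential growth such as mapping class groups and $SL_n(\Z)$.

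We first recall the filling volumes. Let $k\ge 2$, let $X$ be a $(k-1)$-connected CW-complex, and write $\|\beta\|_1$ for the sum of the absolute values of the coefficients of a chain $\beta$. For an integral $(k-1)$-cycle $\alpha$ and $\K=\R$ or $\Z$, set
$$\FV^k_{X,\K}(\alpha)=\inf\{\|\beta\|_1\mid \beta\in C_k(X;\K),\ \partial\beta=\alpha\},$$
and let $\FV^k_{X,\K}(n)$ be the supremum over cycles of norm at most $n$. An action on $X$ is \emph{geometric} if it is cocompact, properly discontinuous, and by automorphisms. A group $G$ of type $\FP^k$ acts geometrically on some such $X$, and the growth rate $\FV^k_{G,\K}$ does not depend on the choice \cite[Lemma 1]{Y11}.

\begin{dfn}[Euclidean groups]
  A group $G$ is \emph{Euclidean up to dimension $k$} if it is of type $\FP^k$ and $\FV^i_{G,\Z}(n)\preceq n^{i/(i-1)}$ for $2\le i\le k$.
\end{dfn}

\begin{dfn}[Nagata dimension, see \cite{LS}]\label{dfn:nagata}
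  A space with an integer-valued metric has \emph{finite Nagata dimension} if there are $M$ and $c$ such that, for every $r\ge 1$, it has a cover by sets of diameter at most $cr$, colored with $M$ colors, in which distinct sets of the same color are more than $10r$ apart.
\end{dfn}

For a word metric, this says that the asymptotic Assouad--Nagata dimension is finite. The property passes to finite products and to quasi-isometrically embedded subspaces.

\begin{thm}\label{thm:main}
  Suppose that $G$ has finite Nagata dimension and is Euclidean up to dimension $k$, and let $X$ be a $(k-1)$-connected CW-complex on which $G$ acts geometrically. There is a $C$ such that, for every integral $(k-1)$-cycle $\alpha$ in $X$,
  $$\FV^k_{X,\R}(\alpha)\le \FV^k_{X,\Z}(\alpha)\le C\,\FV^k_{X,\R}(\alpha).$$
\end{thm}

We will deduce this from a statement about metric spaces which has no connectivity hypothesis. An \emph{$i$-simplex} of a metric space is an ordered tuple $(v_0,\dots,v_i)$ of points, and a \emph{chain} is a finite combination of simplices, with the usual boundary. A \emph{unit chain} is one whose simplices have diameter at most $1$.

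\begin{thm}\label{thm:metric}
  Let $X$ be a space with an integer-valued metric and finite Nagata dimension. If $\beta$ is a real unit $k$-chain whose boundary is integral, then there is an integral chain $\beta'=\sum n_\sigma\sigma$ with $\partial\beta'=\partial\beta$ and
  $$\sum |n_\sigma|(\diam\sigma)^k\le C\|\beta\|_1,$$
  where $C$ depends only on $k$, $M$, and $c$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  The chain maps and the homotopy in the proof of \cite[Lemma 1]{Y11} are integral and bounded, and the boundary operator is bounded. So the conclusion does not depend on $X$, and we may take $X$ to be a simplicial complex. Give its vertex set the path metric.

  We define a chain map $\psi$ from tuples of dimension at most $k$ to simplicial chains, with $\|\psi(\sigma)\|_1\le C(\diam\sigma)^i$ for each $i$-simplex $\sigma$ with $i\ge 1$. If the entries of $\sigma$ span a simplex of $X$, then $\psi(\sigma)$ is that oriented simplex, or zero if an entry repeats. Other pairs go to geodesics. For any other $\sigma$, induction shows that $\psi(\partial\sigma)$ is a cycle of norm at most $C(\diam\sigma)^{i-1}$, and we fill it using the Euclidean inequality.

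  Ordering the vertices turns a real filling of $\alpha$ into a unit chain $\beta$ of the same norm, with $\partial\beta$ integral and $\psi(\partial\beta)=\alpha$. Then $\psi(\beta')$ is the required integral filling.
\end{proof}

We turn to Theorem \ref{thm:metric}. Let $\T=\R/\Z$, with $|\theta|$ the distance to $\Z$, and let $A$ be the reduction of $\beta$ mod $1$. This is a unit $k$-cycle with coefficients in $\T$, and $\|A\|_1\le\|\beta\|_1$. We will approximate $A$ at each scale, lift the approximations to real chains, and pay for the places where the lifts fail to be cycles or fail to agree. The main point is that, outside a set of places and scales of total size $O(\|A\|_1)$, the cycle $A$ is either negligible or close to a multiple of a quasi-isometrically embedded $k$-cube.

This general plan is that of \cite{Y18}, and the use of Lipschitz maps with large images goes back to David and Semmes \cite{DS}. Finding good scales by telescoping a monotone quantity is the method of quantitative differentiation, as in \cite{CKN}. Lemma \ref{lem:poincare} is a truncated, discrete form of the bounded variation of slices \cite{AK,White99}, and Lemma \ref{lem:pointwise} follows the usual proof of Haj{\l}asz's inequality \cite{Haj}. Nagata covers are used to approximate chains in \cite{BWY}, and our nested partitions are a variant of the covers in \cite{LS}. The monotone quantity $w$ below replaces uniform rectifiability.

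The proof has four parameters $b,\epsilon,L,\eta$, chosen in that order, with $b$ and $L$ large integers and $\epsilon$ and $\eta$ small. The integers $K_0$ and $K$ below depend only on $k$, so $b$ can be taken large compared to them. The letter $C$ denotes constants depending on $k,M,c,b$. Constants implicit in $O(\cdot)$ may also depend on $\epsilon$ and $L$, but not on $\eta$. We write $N_t(E)$ and $B(z,t)$ for closed neighborhoods and balls, $|x|$ for the sup norm on $\Z^k$, and $Q(t)=\{x\in\Z^k\mid |x|\le t\}$. If $\alpha$ is a chain, $\alpha|E$ is the part of $\alpha$ made of simplices whose first vertex is in $E$.

We will construct several chain homotopies by acyclic carriers. Each carrier will be a cube of bounded dimension or the complex of all tuples in a set. These have chain contractions of bounded norm, so the homotopies are bounded in dimensions up to $k$.

Chains will be approximated by cubical ones. Let $f=(f_a)_{a\in I}$ be an ordered family of functions $X\to\Z$, all but finitely many of which are constant on any given finite set. The Alexander--Whitney formula gives a chain map $f_*$ to the cubical chains of $\R^I$. The coefficient of a face $\prod\kappa_a$ in $f_*\sigma$ is the value on $\sigma$ of the ordered cup product of the cochains
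$$\one_{\{f_a=m\}}\quad\text{if }\kappa_a=\{m\},\qquad\qquad \delta\one_{\{f_a>m\}}\quad\text{if }\kappa_a=[m,m+1].$$
The chain $f_*\sigma$ lies in the smallest box containing the images of the vertices of $\sigma$. Forgetting some of the $f_a$ corresponds to composing with a coordinate projection.

A \emph{projection} of $X$ is a map $F:X\to\Z^k$ with $1$-Lipschitz coordinates. For $x\in\Z^k$, let
$$J_{F,x}=\delta\one_{\{F_1>x_1\}}\cup\dots\cup\delta\one_{\{F_k>x_k\}}.$$
A simplex lies \emph{over} $x$ if this cochain does not vanish on it. A unit simplex lies over at most one $x$, and then $|F(v)-x|\le1$ for all its vertices. With $F$ understood, let $u_x(E)=J_{F,x}(A|E)\in\T$, and let $\lambda_x(E)$ be the norm of the part of $A|E$ over $x$. Put $h(t)=1-e^{-t}$ and
$$w_x(E)=|u_x(E)|+\epsilon\, h(\lambda_x(E))\le 1.$$
Note that $|u_x(E')|\le 2h(\lambda_x(E))$ whenever $E'\subset E$. Maximizing over all projections, define
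$$p(E)=\max_F\sum_x|u_x(E)|,\quad \mu(E)=\max_F\sum_x h(\lambda_x(E)),\quad w(E)=\max_F\sum_x w_x(E).$$
The maxima exist because $A$ is finite. All of $w_x,p,\mu,w$ are subadditive on disjoint unions, $\mu$ is monotone, and
$$w(E)\le\min\{2\|A|E\|_1,\ (\diam E+3)^k\}.$$
Finally, let $\omega_q(E)=p(E)+q^{-1}(\diam E+2)\mu(E)$. Then
\begin{equation}\label{eq:omega}
\begin{aligned}
  \omega_q(E)&\le 2w(E)&&\text{if }\diam E+2\le\epsilon q,\\
  \omega_q(E)&\le 5\mu(E)\le 5w(E)/\epsilon&&\text{if }\diam E\le q.
\end{aligned}
\end{equation}

Let $\phi:X\to\Z$ be $1$-Lipschitz. A \emph{random cut of mesh $q$} is either the function $\one_{\{\phi>t\}}$, with $t$ uniform in an interval of at least $q$ integers, or the function $\lceil(\phi-t)/q\rceil$, with $t$ uniform in $\{0,\dots,q-1\}$. It is \emph{active} on a set if it is nonconstant there for some value of $t$.

\begin{lemma}\label{lem:cuts}
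  Let $\diam E\le q$, and let $f$ be a family of independent random cuts of mesh $q$, at most $n$ of which are active on $N_1(E)$. Then
  $$\E\|f_*(A|E)\|_1\le C(k,n)\,q^{-k}\omega_q(E).$$
\end{lemma}
\begin{proof}
  Fix $k$ of the active cuts, let $F$ be the projection formed by their functions $\phi$, and consider the faces parallel to these $k$ coordinates. A given $x\in\Z^k$ is a point where all $k$ cuts jump with probability at most $q^{-k}$. If it is, and if the other cuts are constant on $N_1(E)$, then $x$ contributes one face, with coefficient $u_x(E)$. The other cuts fail to be constant with probability at most $n(\diam E+2)/q$, independently of the first $k$. In that case $x$ contributes at most $4^n$ faces, each with coefficient of size at most $2h(\lambda_x(E))$. Now sum over $x$ and over the choices of $k$ cuts.
\end{proof}

\begin{lemma}\label{lem:poincare}
  Let $F$ be a projection, $\phi:X\to\Z$ a $1$-Lipschitz function, $I\subset\Z$ a finite set, and $Q\subset\Z^k$ a cube with $q$ points on a side. For any partition of $X$,
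  $$\avg_{x,x'\in Q}\ \sum_{t\in I}\big|u_x(\{\phi\le t\})-u_{x'}(\{\phi\le t\})\big|\le 4k\,q^{1-k}\sum_E\omega_q(E).$$
  The last sum is over the parts $E$ which contain a point $v$ with $\phi(v)\in I\cup(I+1)$ and with $F(v)$ within distance $1$ of $Q$.
\end{lemma}
\begin{proof}
  Changing one coordinate at a time, we reduce to pairs which differ only in the $a$-th coordinate, at the cost of a factor $k$. Say $x_a<x'_a$, and let $\chi=\one_{\{x_a<F_a\le x_a'\}}$. Then $J_{F,x}-J_{F,x'}=\pm\delta\gamma$, where $\gamma$ is obtained from $J_{F,x}$ by replacing the $a$-th factor with $\chi$. Since $A$ is a cycle,
  $$u_x(\{\phi\le t\})-u_{x'}(\{\phi\le t\})=\pm(\delta\one_{\{\phi>t\}}\cup\gamma)(A).$$
  Up to the factor $\chi$, this cochain is $J_{F',x''}$, where $F'$ consists of $\phi$ and the $F_i$ with $i\ne a$, and $x''$ consists of $t$ and the corresponding $x_i$. Only the parts $E$ in the statement contribute. Summed over $x''$, the contribution of $E$ is at most $p(E)$ if $\chi$ is constant on $N_1(E)$, and at most $2\mu(E)$ in any case. The proportion of pairs $(x_a,x_a')$ for which $\chi$ is not constant is at most $2(\diam E+2)/q$.
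\end{proof}

Next we set up the scales. Let $r_j=b^j$, and for $j\ge1$ let $\cU_j$ be a cover as in Definition \ref{dfn:nagata} with $r=r_j$. For each color we build nested partitions $\cP_j$ of $X$, whose members we call \emph{pieces} of level $j$. For $j\le0$ the pieces are singletons. To obtain $\cP_j$ from $\cP_{j-1}$, take each $U\in\cU_j$ of the given color and merge all pieces which meet $N_{2r_j}(U)$ into one piece $P_U$. The remaining pieces are left alone. By induction, no piece is merged twice, and pieces of level $j$ have diameter at most $(c+6)r_j\le r_{j+1}$. We regard the color and level as part of the data of a piece.

For $P\in\cP_i$, the \emph{subpieces of depth $n$} are the pieces $E\in\cP_{i-n}$ contained in $P$. Define
$$D_n(P)=\sum_{E\text{ of depth }n}w(E)-w(P)\ge0,\qquad D(P)=\sum_{n\ge1}2^{-n}D_n(P).$$
The numbers $\sum_{P\in\cP_i}w(P)$ are nonincreasing in $i$ and at most $2\|A\|_1$. So the sum of $D_n$ over all pieces of one color and positive level telescopes, and is at most $2n\|A\|_1$. Over all colors,
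\begin{equation}\label{eq:carleson}
  \sum_P D(P)\le 4M\|A\|_1.
\end{equation}
If $F$ realizes the maximum in $w(P)$, then
\begin{equation}\label{eq:split}
  D_n(P)=\sum_E\Big(w(E)-\sum_xw_x(E)\Big)+\sum_x\Big(\sum_Ew_x(E)-w_x(P)\Big),
\end{equation}
and every term in parentheses is nonnegative.

For $j\ge 2L$, a \emph{node of level $j$} is a set $V\in\cU_{j+2}$. When a node is under discussion we write
$$r=r_j,\qquad s=r_{j-L},\qquad \ell=r_{j+9},\qquad V^i=N_{ir_{j+2}}(V).$$
We have $\diam V^3\le r_{j+3}$, and since $L$ is large, $\epsilon^{-2}\le s\le\epsilon r/3$. Choose $y\in V$ and $U\in\cU_{j+L}$ containing $y$, and set $P=P(V)=P_U$ and $D=D(P)$. Thus $P\supset B(y,2r_{j+L})$. Let $F$ be a projection which realizes $w(P)$, with $F(y)=0$. The subpieces of $P$ of depth $2L+1$ have diameter at most $s$, and we call them the \emph{grains} of $V$. Let $w[V]$ be the sum of $w(E)$ over the grains which meet $V^3$. The data of a second node $V'$ will carry primes.

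\begin{dfn}[Types of nodes]
  A node is \emph{light} if $w[V]\le\sqrt\epsilon\,r^k$. A node which is not light is \emph{bad} if $D>\eta r^k$ and \emph{flat} otherwise. The \emph{weight} of a node is $r^k$. Nodes $V,V'$ of levels $j,j'$ are \emph{adjacent} if $|j-j'|\le1$ and $d(V,V')\le r_{j+3}+r_{j'+3}$.
\end{dfn}

The next two lemmas describe $A$ near a flat node.

\begin{lemma}\label{lem:pointwise}
  Let $V$ be a node, $\epsilon\le\vartheta\le1$, and $\ell\le\ell_0\le b\ell$. Suppose that $w_x(P)\le\vartheta$ for all $x\in Q(40\ell_0)$ outside a finite set $Z$. Then there is a set $Z'$ with $|Z'|=O(D+|Z|)$ such that, for all $x,x'\in Q(\ell_0)\setminus Z'$ and all $z\in B(y,r_{j+L}/2)$,
  $$\sum_{0\le t<r_{j+L}/2}\big|u_x(B(z,t))-u_{x'}(B(z,t))\big|\le K_0\vartheta\,(|x-x'|+s).$$
\end{lemma}
\begin{proof}
  Fix $z$ and call the left side $\varrho(x,x')$; this is a pseudometric. Let $q$ range over the powers of $2$ up to $8\ell_0$. Put $Q_q(x)=\{x'\mid |x'-x|<q\}$, and let $\osc_q(x)$ be the average of $\varrho$ over pairs in $Q_q(x)$. Let $q_1$ be the least power of $2$ with $q_1\ge|x-x'|$. Passing through nested cubes from $\{x\}$ up to $Q_{2q_1}(x)\supset Q_{q_1}(x')$ and down to $\{x'\}$ gives
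  \begin{equation}\label{eq:chain}
    \varrho(x,x')\le 3^k\sum_{q\le4|x-x'|}\big(\osc_q(x)+\osc_q(x')\big).
  \end{equation}

  Let $n(q)$ be the least $n$ such that $r_{j+L-n+1}\le\epsilon q/2$ or $n=j+L$. Subpieces of $P$ of this depth have diameter at most $\epsilon q/2$, and $2^{n(q)}=O((r/q)^{1/2})$ because $b\ge4$. Define a measure $\nu_q$ on $\Z^k$ from \eqref{eq:split} with $n=n(q)$: place the term indexed by $E$ at a point of $F(E)$, place the term indexed by $x$ at $x$, and add a unit mass at each point of $Z$. Its total mass is at most $2^{n(q)}D+|Z|$. The subpieces $E$ for which $F(E)$ comes within distance $1$ of $Q_q(x)$ satisfy
  $$\sum w(E)\le\vartheta(8q)^k+\nu_q(Q_{4q}(x)).$$
  By Lemma \ref{lem:poincare} with $\phi=d(\cdot,z)$ and by \eqref{eq:omega}, $\osc_q(x)$ is at most a constant depending on $k$ times
  $$\vartheta q+q^{1-k}\nu_q(Q_{4q}(x)),$$
  with an extra factor $1/\epsilon$ when $q<4/\epsilon$. So \eqref{eq:chain} bounds $\varrho(x,x')$ by a constant depending on $k$ times
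  $$\vartheta(|x-x'|+\epsilon^{-2})+R(x)+R(x'),\qquad R(x)=\epsilon^{-1}\sum_qq^{1-k}\nu_q(Q_{4q}(x)).$$
  The function $R$ does not depend on $z$, and
  $$\sum_xR(x)=O\Big(\sum_q q\big((r/q)^{1/2}D+|Z|\big)\Big)=O\big(r(D+|Z|)\big).$$
  Take $Z'=\{R>\epsilon s\}$.
\end{proof}

\begin{lemma}\label{lem:sheet}
  Let $V$ be flat. There are a $\theta\in\T$ with $|\theta|\ge100\epsilon$ and a map $g:Q(4\ell/s)\to P$, with image $\Sigma$, which have the following properties.
  \begin{enumerate}
  \item[(a)] $|F(g(m))-sm|\le Ks$ and $d(g(m),g(m'))\le Ks|m-m'|$. Some point $z_V\in\Sigma$ is within distance $Ks$ of $V^3$.
  \item[(b)] Call a grain \emph{stray} if it meets $F^{-1}(Q(3\ell))$ and is not contained in $N_{Ks}(\Sigma)$. The sum of $w(E)$ over the stray grains is $O(D)$.
  \item[(c)] Suppose that $z\in\Sigma$, $|F(z)|\le2\ell$, and $s\le t\le r$. If disjoint sets $E_i\subset P$ cover $B(z,3Kt)$, then $\sum w(E_i)\ge|\theta|t^k/2$.
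  \item[(d)] $\displaystyle\sum_{x\in Q(2\ell)}\ \avg_{2Ks\le t<3Ks}|u_x(N_t(\Sigma))-\theta|=O(D)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  In this proof $E$ ranges over grains. We first show that most fibers are concentrated in one grain. Let
  $$\Lambda(x)=\sum_Eh(\lambda_x(E))-h(\lambda_x(P)).$$
  By \eqref{eq:split}, $\sum_x\Lambda(x)=O(D)$. Since $h(a+t)-h(a)=e^{-a}h(t)$, every union of grains $E_0$ satisfies
  \begin{equation}\label{eq:concave}
    \Lambda(x)\ge h(\lambda_x(E_0))\sum_{E\not\subset E_0}h(\lambda_x(E)).
  \end{equation}
  Let $Z_0=\{\Lambda>h(\epsilon/3)^2/2\}$, and let $P_x$ be a grain on which $\lambda_x$ is largest. Suppose that $x\notin Z_0$ and $\lambda_x(P)\ge\epsilon$. Then $\lambda_x(P_x)\ge\epsilon/3$, for otherwise we could divide the grains into two groups of mass at least $\epsilon/3$, contradicting \eqref{eq:concave}. Taking $E_0=P_x$ gives
  \begin{equation}\label{eq:others}
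    \sum_{E\ne P_x}h(\lambda_x(E))\le\Lambda(x)/h(\epsilon/3).
  \end{equation}
  It follows that $\lambda_x(P\setminus P_x)\le\epsilon$ for every $x\notin Z_0$. For such $x$ and any $S\subset P$, the value $u_x(S)$ is within $\epsilon$ of $u_x(P_x)$ if $S\supset P_x$, and within $\epsilon$ of $0$ if $S\cap P_x=\emptyset$.

  Let $Z_1$ be the exceptional set of Lemma \ref{lem:pointwise} for $\vartheta=1$, $\ell_0=b\ell$, and $Z=\emptyset$. Both $Z_0$ and $Z_1$ have $O(D)$ elements. By \eqref{eq:split}, the difference between $w[V]$ and
  $$\sum_{x\notin Z_0\cup Z_1}\ \sum_{E\cap V^3\ne\emptyset}w_x(E)$$
  is $O(D)=O(\eta r^k)$. At most $Cr^k$ values of $x$ contribute to this sum, and $V$ is not light, so one of them, $x_0$, contributes at least $\sqrt\epsilon/C$. As $\epsilon$ is small, $P_{x_0}$ meets $V^3$ and $\theta_0=u_{x_0}(P_{x_0})$ satisfies $|\theta_0|\ge200\epsilon$.

  Let $x\in Q(b\ell)\setminus(Z_0\cup Z_1)$ and $z\in P_{x_0}$. By Lemma \ref{lem:pointwise}, there is a radius $t\le4K_0b\ell/\epsilon$ such that $B(z,t)$ contains $P_{x_0}$, either contains or misses $P_x$, and satisfies
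  $$|u_x(B(z,t))-u_{x_0}(B(z,t))|\le\epsilon.$$
  Indeed, the first two conditions exclude at most $2s+2$ radii. Hence
  $$P_x\subset B(z,4K_0b\ell/\epsilon),\qquad |u_x(P_x)-\theta_0|\le3\epsilon,\qquad w_x(P)\le2|\theta_0|.$$

  Now apply Lemma \ref{lem:pointwise} again, with $\vartheta=2|\theta_0|$, $\ell_0=5\ell$, and exceptional set $Z_0\cup Z_1$. Let $Z$ be the union of $Z_0$, $Z_1$, and the resulting set, so that $|Z|=O(D)<s^k$. Let $x,x'\in Q(5\ell)\setminus Z$ and $z\in P_x$. Each radius $t$ with $s\le t<d(z,P_{x'})$ contributes at least $|\theta_0|/2$ to the sum in that lemma. The factor $|\theta_0|$ cancels, and we obtain
  $$\diam(P_x\cup P_{x'})\le(4K_0+3)(|x-x'|+s).$$
  Let $K=4(4K_0+3)$. For each $m$, choose $x\notin Z$ with $|x-sm|\le s$, and choose $g(m)\in P_x$. This gives the inequalities in (a), and $P_x\subset N_{Ks}(\Sigma)$ for all $x\in Q(4\ell)\setminus Z$.

  For (b), we may replace $w(E)$ with $\sum_xw_x(E)$ and discard all $x\in Z$, since by \eqref{eq:split} this changes the total by $O(D)$. For the remaining $x$, no stray grain equals $P_x$, so the stray grains contribute $O(\Lambda(x))$ by \eqref{eq:others}. This proves (b). In particular, some grain which meets $V^3$ is not stray, which gives $z_V$.

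  For (d), Lemma \ref{lem:poincare} with $\phi=d(\cdot,\Sigma)$ involves only stray grains. So the average of $|u_x(N_t(\Sigma))-u_{x'}(N_t(\Sigma))|$ over $x,x'\in Q(2\ell)$ and $t$ is $O(D/r^k)$. The same bound holds for $|u_x(N_t(\Sigma))-u_x(N_{t'}(\Sigma))|$, averaged over $x$, because this difference is carried by stray grains. Thus (d) holds with $\theta=u_{x'}(N_{t'}(\Sigma))$ for some $x'$ and $t'$. Comparing with the points $x\notin Z$ shows that $|\theta-\theta_0|\le5\epsilon$.

  For (c), let $z=g(m)$. At least $t^k$ points $x\notin Z$ satisfy $|x-sm|\le t$. For each of them $P_x\subset B(z,3Kt)$, so $|u_x(\bigcup E_i)|\ge|\theta|/2$. Now use subadditivity.
\end{proof}

Part (a) implies that, for any point $v$,
\begin{equation}\label{eq:inverse}
  d(v,\Sigma)\le a\quad\Longrightarrow\quad d(v,g(m))\le a+K\big(a+Ks+|F(v)-sm|\big).
\end{equation}
Part (c), with $t=r$ and the grains of $V'$ as the sets $E_i$, shows that
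\begin{equation}\label{eq:light}
  \text{if $V'$ is light and adjacent to $V$, and $\Sigma$ meets $(V')^2$, then $|\theta|\le C\sqrt\epsilon$.}
\end{equation}
Here we take $t=r/b$ instead if $V'$ has the lower level.

Subdivide the cubical grid on the domain of $g$ into ordered simplices in the standard way. Applying $g$ to the vertices gives a chain map $g_\#$ from this grid to chains in $X$. Let $\Gamma$ be the image of the sum of all $k$-cubes. It is an integral chain whose simplices have diameter at most $Ks$.

Let $V'$ be a flat node adjacent to $V$, possibly $V$ itself. The ball $B(y,2r_{j+7})$ does not meet $\partial\Gamma'$. Every point $z\in\Sigma'$ in this ball is within distance $4Kbs$ of $\Sigma$. Indeed, by (c) for $V'$, the grains of $V$ which meet $B(z,3Ks')$ have total $w$ at least $50\epsilon(s')^k$, so by (b) they are not all stray. By \eqref{eq:inverse}, the boundary of the $k$-chain $F_*(\Gamma'|B(y,r_{j+7}))$ in $\R^k$ misses $Q(3r_{j+6})$. Therefore the integer
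$$\deg(V,V')=J_{F,x}\big(\Gamma'|B(y,r_{j+7})\big),\qquad x\in Q(2r_{j+6}),$$
does not depend on $x$. Since $F\circ g$ is within $Ks$ of the map $m\mapsto sm$, we have $\deg(V,V)=1$.

We now compare the cubical approximations of $A$, $\Gamma$, and $\Gamma'$. Let $s_*=b^3s$. For a cell $e$ of the grid, let $B_e$ be the union of the balls $B(g(m),s_*)$ over the vertices $m$ of $e$. Let $B$ be a subset of $B(y,r_{j+6})$. Let $f$ be a family of independent $\{0,1\}$-valued random cuts of mesh $s$, at most $2M+k$ of which are active on any set of diameter $3s_*$. Write $\Box(e)$ for the smallest face of the cube which contains $f(B_e)$. A $k$-face is \emph{exposed} if it lies in $\Box(e)$ for some $e$ such that $B_e$ meets $B$ and either $B_e\not\subset B$ or $\dim\Box(e)>k$.

\begin{lemma}\label{lem:model}
  On the faces which are not exposed, the following hold.
  \begin{enumerate}
  \item[(a)] $f_*(\Gamma'|B)=\deg(V,V')f_*(\Gamma|B)$ for each flat $V'$ adjacent to $V$.
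  \item[(b)] The norm of $f_*(A|B)-\theta f_*(\Gamma|B)$ is at most $\sum_EW_E+O(D/r^k)$. Here $E$ ranges over the stray grains which meet $B$, each $W_E\ge0$ depends only on the cuts active on $N_1(E)$, and $\E\sum_EW_E=O(D/r^k)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\bar F$ be the family $\lceil(F_a-t_a)/s\rceil$, $1\le a\le k$, of independent random cuts. The coefficient of a $k$-cell $e$ in $\bar F_*\alpha$ is $J_{F,x_e}(\alpha)$, where $x_e=sm+(t_a)$ and $m$ is the least vertex of $e$.

  In the product of the cube and the grid, let $\mathcal Y$ be the subcomplex of cells $\kappa\times e$ such that $\kappa\subset\Box(m)$ for every vertex $m$ of $e$. Let $\pi$ and $\pi'$ be its projections to the two factors. The chain maps $\pi$ and $f_*g_\#\pi'$ are both carried by $\kappa\times e\mapsto\Box(e)$. So they are homotopic by a homotopy $H$ with the same carrier and with norm at most $C$.

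  Let $\alpha$ be a $k$-chain whose simplices have diameter at most $Kbs$ and first vertex in $B\cap N_{4Kbs}(\Sigma)$. By \eqref{eq:inverse}, $\hat\alpha=(f,\bar F)_*\alpha$ lies in $\mathcal Y$, and each simplex of $\alpha$ lies well inside $B_e$ for every cell $\kappa\times e$ to which it contributes. The map $H$ vanishes on a $k$-cell whose carrier has dimension at most $k$, so $\partial H\hat\alpha$ is supported on exposed faces. Away from those faces,
  \begin{equation}\label{eq:homotopy}
    f_*\alpha=f_*g_\#\bar F_*\alpha+H\partial\hat\alpha.
  \end{equation}
  Simplices of $\partial\alpha$ which are within distance $Kbs$ of both $B$ and its complement contribute only to exposed faces. So do the cells $e$ with $B_e\not\subset B$ in the first term on the right, and the same is true of their contributions to $f_*(\Gamma|B)$.

  For (a), take $\alpha=\Gamma'|B$. All of $\partial\alpha$ is of the kind just described, and the cells with $B_e\subset B$ have coefficient $\deg(V,V')$ in $\bar F_*\alpha$.

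  For (b), choose $t$ uniformly in $[2Ks,3Ks)$, put $N=N_t(\Sigma)$, and let $\hat f=(\one_N,f,\bar F)$. Write
  $$\hat f_*(A|B)=\{1\}\times a_1+[0,1]\times a'+\{0\}\times a_0.$$
  Then $f_*(A|B)=\pi a_1+\pi a_0$, and $a_1=\hat\alpha$ for $\alpha=A|(B\cap N)$. Since $A$ is a cycle, $\partial a_1=-a'$ up to terms which come from the boundary of $B$. If $B_e\subset B$, the coefficient of $e$ in $\bar F_*\alpha$ is $u_{x_e}(N)$. By \eqref{eq:homotopy}, the norm in (b) is at most
  $$\|a_0\|_1+C\|a'\|_1+C\sum_{B_e\subset B}|u_{x_e}(N)-\theta|.$$
  Average this over $t$ and the $t_a$. The last sum becomes $O(D/r^k)$ by Lemma \ref{lem:sheet}(d). The chains $a_0$ and $a'$ come from stray grains only, so we may take $W_E$ to be $C$ times the average of $\|\hat f_*(A|E\cap B)\|_1$. The bound on its mean follows from Lemma \ref{lem:cuts}, \eqref{eq:omega}, and Lemma \ref{lem:sheet}(b).
\end{proof}

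\begin{lemma}\label{lem:compare}
  If $V,V',V''$ are pairwise adjacent flat nodes, then
  $$\deg(V,V'')=\deg(V,V')\deg(V',V''),\qquad \deg(V,V')=\pm1,$$
  $$|\theta-\deg(V,V')\theta'|=O\big((D+D')/r^k\big).$$
\end{lemma}
\begin{proof}
  Apply Lemma \ref{lem:model} to the node $V'$, with $B=B(y,r_{j+4})$ and with the $k$ cuts $\one_{\{F_a>x_a\}}$, where $x$ is uniform in $Q(r)$. The cube has a single $k$-face, whose coefficient is given by $J_{F,x}$. Points near $\Sigma$ whose images under $F$ are near $Q(r)$ lie within distance $5Kr_{j+3}$ of $y$, by \eqref{eq:inverse}, so they are deep inside $B$. Since $\Sigma'$ stays near $\Sigma$, the face is not exposed, and $J_{F,x}(\Gamma'|B)=\deg(V,V')$. The same holds for $\Gamma''$.

  Part (a) of that lemma now gives the product formula, and taking $V''=V$ shows that the degrees are $\pm1$. Part (b) gives
  $$\E|u_x(B)-\deg(V,V')\theta'|=O(D'/r^k).$$
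  Comparing this with the case $V'=V$ gives the last estimate.
\end{proof}

To lift $A$ near a flat node we must lift $\theta$ to a real number. The choices cannot always be made consistently, but we will see that the inconsistencies have small total weight. We need two counting bounds. Let $P=P_U$ be a piece of level $i+L$. Its subpieces of depth $n$ have total $w$ at most $O(r_i^k)+2^nD(P)$. A grain meets $V^3$ for at most $M$ nodes $V$ of level $i$, so
\begin{equation}\label{eq:count1}
  \sum_{P(V)=P}w[V]=O\big(r_i^k+D(P)\big).
\end{equation}
Next, for $n\ge-1$, apply Lemma \ref{lem:sheet}(c) at the point $z_V$ of each flat node $V$ of level $i-n$ near $U$, using the subpieces of $P$ of level $i-n$. Each subpiece is used at most $M$ times, so
\begin{equation}\label{eq:count2}
  \sum_{\substack{V\text{ flat of level }i-n\\ d(V,U)\le r_{i+7}}}r_{i-n}^k=O\big(r_i^k+2^nD(P)\big).
\end{equation}
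In particular, a piece equals $P(V)$ for only $O(1)$ flat nodes $V$, and a flat node is adjacent to only $O(1)$ flat nodes. Since $w[V]\le2\|A\|_1$, there is a level $j_1>2L$ at and above which all nodes are light. Only finitely many nodes are not light.

Given lifts $\tilde\theta\in\R$ for the flat nodes, call two adjacent flat nodes \emph{compatible} if $|\tilde\theta-\deg(V,V')\tilde\theta'|\le2/3$. By Lemma \ref{lem:compare}, this difference is then $O(\eta)$. A node is \emph{marked} if it is bad, or if it is flat and incompatible with some adjacent flat node.

\begin{lemma}\label{lem:signs}
  The lifts can be chosen so that $|\tilde\theta|<1$, so that $|\tilde\theta|=|\theta|$ whenever $|\theta|<1/4$, and so that the marked nodes have total weight $O(\eta^{-1}\|A\|_1)$.
\end{lemma}
\begin{proof}
  A bad node has weight $O(w[V])$, and $D(P)>\eta r^k$ for its piece. By \eqref{eq:count1} and \eqref{eq:carleson}, the bad nodes have total weight $O(\eta^{-1}\|A\|_1)$. By Lemma \ref{lem:compare} and \eqref{eq:carleson},
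  $$\sum r^k\big||\theta|-|\theta'|\big|=O(\|A\|_1),$$
  where the sum is over adjacent pairs of flat nodes. So there is a $\tau\in[1/4,1/3]$ such that the pairs for which exactly one of $|\theta|,|\theta'|$ is less than $\tau$ have total weight $O(\|A\|_1)$. Let $\cM$ consist of the bad nodes and the members of these pairs.

  Call a flat node \emph{small} if $|\theta|<\tau$ and \emph{large} otherwise. Small nodes get the smallest lift, so adjacent small nodes are compatible. A large node gets the lift in $o(V)\cdot[1/4,3/4]$, for a sign $o(V)$ to be chosen. Adjacent large nodes are compatible if
  \begin{equation}\label{eq:sign}
    o(V)\,o(V')\deg(V,V')=1.
  \end{equation}

  Give each node $V'$ an independent number $t_{V'}$, uniform in $[0,r_{j'+2})$. The \emph{parent} of a large node $V$ of level $j$ is the node $V'$ of level $j+1$ and of least color such that $d(z_V,V')\le t_{V'}$. It is adjacent to $V$, and by \eqref{eq:light} it is not light. Thus it is large or belongs to $\cM$. Choose the signs from the top level down, so that \eqref{eq:sign} holds for a node and its parent whenever both are large, and arbitrarily otherwise.

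  Let $V,V'$ be adjacent large nodes, where $V$ has level $j\le j'$. Let $n(V)$ be the least $n\ge0$ such that some node of $\cM$ of level $j+n$ is within distance $r_{j+n+5}$ of $V$. All ancestors of $V$ and $V'$ of level less than $j+n(V)$ are large, so $n(V)$ is finite. Repeatedly replace a node of least level in the pair with its parent. At each step the three nodes involved are pairwise adjacent. By Lemma \ref{lem:compare}, the left side of \eqref{eq:sign} does not change while the nodes are large. So $V$ and $V'$ are compatible if their ancestors coincide below level $j+n(V)$.

  For $i\ge j+2$, the base points $z$ of the two ancestors of level $i$ are at distance at most $c'r_{i+2}$, where $c'$ depends only on $c$. Given the choices up to level $i$, their parents differ with probability at most $Mc'/b\le1/4$. Hence $V$ and $V'$ are incompatible with probability $O(4^{-n(V)})$. Group the nodes $V$ according to $n(V)$ and the piece $P$ of the corresponding node of $\cM$. By \eqref{eq:count2}, the expected weight of the incompatible large pairs is at most a constant times
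  $$\sum_{P}\sum_{n\ge0}4^{-n}\big(r_i^k+2^nD(P)\big),$$
  where $P$ ranges over the pieces of nodes of $\cM$ and $i+L$ is the level of $P$. By \eqref{eq:carleson} and the bound on the weight of $\cM$, this is $O(\eta^{-1}\|A\|_1)$. Some choice does at least as well as the average.
\end{proof}

It remains to choose the approximations. For $U\in\cU_j$, consider the cut $\one_{N_{t_U}(U)}$, with $t_U$ uniform among the integers in $[2r_j,3r_j)$. Let $f^j$ be the family of these cuts, in some order, and let $f^{j,j+1}=(f^j,f^{j+1})$. At most one cut of each color in $f^j$ is active on a set of diameter $2r_j$.

Let $Y_j$ be the union, over $v\in X$, of the smallest faces containing $f^j(B(v,r_j))$. Define $Y'_j$ in the same way from $f^{j,j+1}(B(v,r_j))$. A face of either complex is \emph{located at} $v$ if it lies in the face associated to $v$. There are projections $\pi:Y'_j\to Y_j$ and $\pi':Y'_j\to Y_{j+1}$, and subfaces and projections of a face located at $v$ are located at $v$. If $v\in U\in\cU_j$, the coordinate $U$ equals $1$ on every face located at $v$. Therefore
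\begin{equation}\label{eq:located}
  \text{if a face of $Y_j$ or $Y_j'$ is located at $v$ and at $v'$, then $d(v,v')\le(c+4)r_j$.}
\end{equation}
For a node $V$ of level $j$, let $\|\cdot\|_V$ be the norm of the part of a chain in $Y'_j$ which is located at points of $V^2$.

\begin{lemma}\label{lem:select}
  The $t_U$ can be chosen so that, for every node $V$ of level $j\le j_1+1$, the family $f=f^{j,j+1}$ satisfies $\|f_*A\|_V\le Cw[V]/r^k$. If $V$ is flat, then also
  $$\|f_*\Gamma\|_V\le C,\qquad \|f_*A-\theta f_*\Gamma\|_V=O(\eta),\qquad \|f_*\Gamma'-\deg(V,V')f_*\Gamma\|_V=0$$
  for every flat $V'$ adjacent to $V$.
\end{lemma}
\begin{proof}
  We attach the first of the following sums to every node, and all four to a flat node.
  \begin{enumerate}
  \item The sum of $\|f_*(A|E)\|_1$ over grains which meet $V^3$. By Lemma \ref{lem:cuts} and \eqref{eq:omega}, its mean is at most $Cw[V]/r^k$.
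  \item The sum of $\|f_*\sigma\|_1$ over the simplices of $\Gamma|V^3$, with multiplicity. There are at most $C(r/s)^k$ of them, and each is split by $k$ cuts with probability at most $C(s/r)^k$. So the mean is at most $C$.
  \item The sum $\sum W_E$ from Lemma \ref{lem:model}, with $B=V^3$. Its mean is $O(\eta)$.
  \item The number of cells $e$ such that $B_e$ meets $V^3$ and $\dim\Box(e)>k$. Its mean is at most $C(r/s)^k(s_*/r)^{k+1}\le Cb^{-L}$.
  \end{enumerate}
  Only finitely many of these sums are not identically zero.

  Divide the variables $t_U$ into $2M$ classes according to color and to the parity of the level. Each term of each sum involves at most one variable from each class. Each variable is involved in the sums of at most $2M$ nodes, hence in at most $8M$ sums. Fix the classes one at a time. By Markov's inequality, each variable in the current class has a value for which, in each sum, the conditional mean of the terms involving it grows by a factor of at most $8M+1$. At the end, every sum is at most $(8M+1)^{2M}$ times its mean.

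  The fourth sum is then less than $1$, so it vanishes. By \eqref{eq:located}, no face located in $V^2$ is exposed, and simplices whose first vertex is outside $V^3$ do not contribute to such a face. The lemma follows from Lemma \ref{lem:model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
  Make the choices in Lemmas \ref{lem:signs} and \ref{lem:select}. For $2L\le j\le j_1+1$, let $a_j=f^{j,j+1}_*A$. We lift $a_j$ to a real chain $\tilde a_j$. For each $k$-face of $Y'_j$, choose a point where it is located, and assign the face to a node $V$ of level $j$ containing that point. If $V$ is flat, take the lift of the coefficient which is closest to the corresponding coefficient of $\tilde\theta f^{j,j+1}_*\Gamma$. Otherwise take the smallest lift. By Lemma \ref{lem:select}, the faces assigned to $V$ contribute $O(w[V]/r^k)$ to the norm of $\tilde a_j$. For $j\le j_1$, the chains
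  $$\xi_j=\partial\tilde a_j,\qquad \zeta_j=\pi'\tilde a_j-\pi\tilde a_{j+1}$$
  vanish mod $1$, so they are integral.

  Consider a face of $\xi_j$ or $\zeta_j$, located at $v$. Its coefficient is a signed sum of coefficients of $\tilde a_j$ and $\tilde a_{j+1}$, on faces which we call \emph{relevant}. By \eqref{eq:located}, relevant faces are located only at points within $(c+4)r_{j+1}$ of $v$. So they are assigned to the set $\cV$ of nodes $V$ of level $j$ or $j+1$ with $v\in V^1$. This set has at most $2M$ members, they are pairwise adjacent, and $\|\cdot\|_V$ counts all relevant faces of the level of $V$. We claim that the coefficient is zero if no member of $\cV$ is marked. It is enough to show that its absolute value is less than $1$.

  Suppose first that some $V'\in\cV$ is light. Let $V\in\cV$ be flat. If the approximation of its chain $\Gamma$ is nonzero on a relevant face, then $\Sigma$ meets $(V')^2$, and $|\tilde\theta|\le C\sqrt\epsilon$ by \eqref{eq:light}. So by Lemma \ref{lem:select}, the lifts have total norm at most $C\sqrt\epsilon+O(\eta)<1$ on the relevant faces.

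  Otherwise, all members of $\cV$ are flat and pairwise compatible. Choose $V,V'\in\cV$ of levels $j$ and $j+1$. By Lemma \ref{lem:select}, on the relevant faces $\tilde a_j$ is within $O(\eta)$ of $\tilde\theta f^{j,j+1}_*\Gamma$, and $\tilde a_{j+1}$ is within $O(\eta)$ of $\tilde\theta' f^{j+1,j+2}_*\Gamma'$. Since $\partial\Gamma$ is far from $v$, the coefficient of $\xi_j$ is $O(\eta)$. The coefficient of $\zeta_j$ is within $O(\eta)$ of that of
  $$\pi' f^{j,j+1}_*(\tilde\theta\,\Gamma-\tilde\theta'\Gamma').$$
  On the face in question this equals $(\tilde\theta-\deg(V,V')\tilde\theta')\,\pi'f^{j,j+1}_*\Gamma$, which is also $O(\eta)$. This proves the claim. In particular, $\xi_{j_1}=0$.

  It follows that
  $$\sum_jr_j^k(\|\xi_j\|_1+\|\zeta_j\|_1)=O\Big(\sum_Vw[V]\Big),$$
  where $V$ ranges over the nodes adjacent to marked nodes. The nodes adjacent to a given node use at most $3M$ different pieces $P(V)$. By \eqref{eq:count1}, \eqref{eq:carleson}, and Lemma \ref{lem:signs},
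  \begin{equation}\label{eq:total}
    \sum_jr_j^k(\|\xi_j\|_1+\|\zeta_j\|_1)=O(\eta^{-1}\|A\|_1).
  \end{equation}

  Finally, we return to $X$. Send each vertex of $Y_j$ to a point where it is located, and subdivide the faces to get a chain map $\rho_j$ from $Y_j$ to chains in $X$. By \eqref{eq:located} and acyclic carriers, $\rho_j\pi$ and $\rho_{j+1}\pi'$ are homotopic by an integral homotopy $H_j$. Both $\rho_j$ and $H_j$ have norm at most $C$ and produce simplices of diameter at most $Cr_j$. Since $\xi_j$ is a cycle and $\partial\zeta_j=\pi'\xi_j-\pi\xi_{j+1}$,
  $$\rho_j\pi\xi_j-\rho_{j+1}\pi\xi_{j+1}=\partial(H_j\xi_j+\rho_{j+1}\zeta_j).$$
  Let $j_0=2L$. On unit chains, the identity is homotopic to $\rho_{j_0}f^{j_0}_*$ by a homotopy $H$ with the same bounds. The chain $\zeta=f^{j_0}_*\beta-\pi\tilde a_{j_0}$ is integral and has norm $O(\|\beta\|_1)$, and
  $$\partial\beta-\rho_{j_0}\pi\xi_{j_0}=\partial(H\partial\beta+\rho_{j_0}\zeta).$$
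  Adding these identities, we see that
  $$\beta'=H\partial\beta+\rho_{j_0}\zeta+\sum_{j_0\le j<j_1}(H_j\xi_j+\rho_{j+1}\zeta_j)$$
  is an integral chain with boundary $\partial\beta$. The required bound follows from \eqref{eq:total}, since $r_{j_0}$ and $\eta$ depend only on $k$, $M$, and $c$.
\end{proof}

Theorem \ref{thm:main} has several equivalent or nearly equivalent forms. Parts (a) and (b) below extend the main results of \cite{Y18} from $\R^n$ to groups, with constants independent of $\nu$. Part (c) says that lower bounds obtained from bounded cocycles are always sharp up to a constant.

\begin{cor}\label{cor:forms}
  For $X$ as in Theorem \ref{thm:main}, there is a $C$ with the following properties.
  \begin{enumerate}
  \item[(a)] $\nu\,\FV^k_{X,\Z}(\alpha)\le C\,\FV^k_{X,\Z}(\nu\alpha)$ for all integral $(k-1)$-cycles $\alpha$ and all $\nu\ge1$.
  \item[(b)] Every $k$-cycle $A$ with coefficients in $\Z/\nu$ is the reduction of an integral cycle of norm at most $C\|A\|_1$. Here the size of a residue is its distance to $\nu\Z$.
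  \item[(c)] For every integral $(k-1)$-cycle $\alpha$ there is a real cochain $\phi$ with $\|\delta\phi\|_\infty\le1$ and $\FV^k_{X,\Z}(\alpha)\le C\phi(\alpha)$.
  \end{enumerate}
\end{cor}
\begin{proof}
  For (a), divide a filling of $\nu\alpha$ by $\nu$. For (b), let $\tilde A$ be an integral chain which lifts $A$ and has the same norm. The integral cycle $\partial\tilde A/\nu$ has the real filling $\tilde A/\nu$, so it has an integral filling $\beta'$ of norm at most $C\|A\|_1/\nu$. Take $\tilde A-\nu\beta'$. For (c), apply the Hahn--Banach theorem to the real filling norm.
\end{proof}

Combining Theorem \ref{thm:main} with known results on Nagata dimension and filling functions, we obtain the following:

\begin{cor}
  The conclusions of Theorem \ref{thm:main} and Corollary \ref{cor:forms} hold
  \begin{enumerate}
  \item[(a)] for all $k$, for mapping class groups of surfaces of finite type, finitely generated Coxeter groups, right-angled Artin groups, virtually compact special groups, and groups acting geometrically on products of symmetric spaces of noncompact type and Euclidean buildings;
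  \item[(b)] for $k$ less than the real rank, for irreducible nonuniform lattices in connected semisimple Lie groups with finite center and no compact factors, including $SL_n(\Z)$ for $k\le n-2$;
  \item[(c)] for $k=2$, for polycyclic groups with quadratic Dehn function.
  \end{enumerate}
\end{cor}
\begin{proof}
  The groups in (a) are CAT(0) or automatic \cite{Mosher}, up to finite index, so they have bounded quasi-geodesic combings. Such groups are Euclidean in all dimensions \cite{BD,Wenger}. (Alternatively, coning along the combing as in \cite[Ch.~10]{ECHLPT} gives the map $\psi$ in the proof of Theorem \ref{thm:main} directly.) Trees, Euclidean buildings, and symmetric spaces of noncompact type have finite Nagata dimension \cite{LS}. The remaining groups in (a) embed quasi-isometrically in finite products of trees: see \cite{Hume} for mapping class groups, \cite{DrJ} for Coxeter groups, and \cite{DaJ,HW} for the reduction of Artin and special groups to Coxeter groups.

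  The lattices in (b) embed quasi-isometrically in their symmetric spaces \cite{LMR} and are Euclidean below the rank \cite{LY}. Polycyclic groups have finite Nagata dimension by \cite{HP}.
\end{proof}

For $G=\Z^n$, Theorem \ref{thm:main} is the cellular form of the bound asked for in \cite{Y18}. In general, the examples of Li and Manin show that some hypothesis on $G$ is necessary. The two hypotheses here play separate roles. Finite Nagata dimension is what makes the defects of the lifts summable over all scales, and the Euclidean inequalities are used only to repair a defect of size $r$ with volume $O(r^k)$. We do not know whether either can be weakened for groups. Nilpotent groups with super-quadratic Dehn function satisfy the first and not the second, while Thompson's group $F$ satisfies the second for $k=2$ and not the first. It would be interesting to compare real and integral filling areas in these two cases.

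\end{document}
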